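\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\V}{\mathcal V}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\CS}{\mathcal S}
\newcommand{\ISP}{\mathbb{ISP}}
\newcommand{\HSP}{\mathbb{HSP}}
\newcommand{\rel}[1]{\langle #1\rangle}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\id}{id}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Quasi-identities of finite algebras]{Quasi-identities of finite algebras: deciding the finite basis problem in congruence-distributive varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which decides whether a finite algebra generating a congruence-distributive variety has a finite basis of quasi-identities. The proof moves back and forth between homomorphisms into finite algebras and the ordered set formed by their inverse images. As applications we obtain an effective answer to the question of Gorbunov and Smirnov, which finite lattices have a finite basis of quasi-identities, and we show that it is decidable whether a tabular intermediate or modal logic has a finite basis of admissible rules.
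\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our subject is the quasivariety $\ISP(M)$ generated by a finite algebra $M$ in a congruence-distributive variety, and the question whether finitely many quasi-identities axiomatise it. Every finite algebra with a lattice reduct is of this kind, so the question is of interest in logic as well as in universal algebra.

For identities the position has long been clear. McKenzie \cite{Mc70} showed that every finite lattice has a finite basis of identities, and Baker \cite{Ba} extended this to the congruence-distributive case. Tarski asked for an algorithm to recognise the finitely based algebras among all finite algebras, and McKenzie \cite{Mc96} proved that none exists.

Quasi-identities behave differently. Belkin \cite{Be} found a finite modular lattice which has no finite basis of quasi-identities, and in 1979 Gorbunov and Smirnov \cite{GS} asked which finite lattices have one. There are likewise finite Heyting algebras with no such basis \cite{Dz}, and tabular logics with no finite basis of admissible rules \cite{Ry}. Later work supplied sufficient conditions on both sides. Pigozzi \cite{Pi} proved a finite basis theorem for quasivarieties whose \emph{relative} congruence lattices are distributive, and this was generalised in \cite{MM,DMMN}. Conditions which exclude a finite basis were given by Tumanov \cite{Tu} and by Kravchenko, Nurakunov and Schwidefsky \cite{KNS}. We know of no earlier effective condition which is both necessary and sufficient, even for lattices or for Heyting algebras. We provide one here. Thus the quasi-equational form of Tarski's problem has a positive solution throughout the congruence-distributive case.

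Our use of homomorphisms into finite algebras was suggested by the work of Cabrer and Priestley \cite{CP} on G\"odel algebras. They use two duals of an algebra together. The natural dual consists of homomorphisms $x$ into a finite algebra, and responds well to categorical constructions. The Priestley dual consists of the composites $\omega\circ x$ with a two-valued map $\omega$, and is an ordered set of finite depth. Their applications rest on being able to recover each dual from the other. Our proof contains a similar translation, with every two-valued map allowed as $\omega$. Homomorphisms let us control what happens when algebras are glued together. The ordered set lets us control infinite gluings, and finite depth is the condition which makes this possible. No duality theorem is invoked, and $M$ need not be dualisable. Natural dualities were used earlier by Cabrer and Metcalfe \cite{CM} to find bases of admissible rules for particular varieties.

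Several combinatorial ideas come from elsewhere. Graphs of large girth and chromatic number are a standard means of excluding finite homomorphism dualities; for relational structures such dualities were characterised in \cite{NT} and shown to be decidable in \cite{LLT}. We use the digraphs of Cohen, Havet, Lochet and Nisse \cite{CHLN}, the strict width argument of Feder and Vardi \cite{FV}, and the colouring method of Ne\v set\v ril and Ossona de Mendez \cite{NO}. Our use of trees in which certain paths are bounded has a precedent in Boja\'nczyk's work on finite models of two-way automata \cite{Bo}.

The paper is arranged as follows. In Section~\ref{sec:types} we attach a finite invariant, its type, to each homomorphism into a finite algebra. In Section~\ref{sec:digraphs} we show that copies of an algebra can be glued along a digraph of large chromatic number without enlarging types. Section~\ref{sec:order} contains the translation to ordered sets and back, and applies it to infinite trees of algebras. In Section~\ref{sec:bases} we combine these tools to show that a finite basis fails to exist exactly when a certain tree can be tiled (Theorem~\ref{thm:criterion}). Decidability follows (Theorem~\ref{thm:main}). Section~\ref{sec:appl} gives the applications.

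We make no attempt at efficiency, and our bounds are very large. We do not treat finite algebras outside congruence-distributive varieties. Nor do we settle Tumanov's conjecture that a finite modular lattice has a finite basis only when its quasivariety is a variety.

\section{Homomorphisms and their types}\label{sec:types}

We fix a finite set $\M$ of pairwise non-isomorphic finite algebras, of a finite signature, such that $\V=\HSP(\M)$ is congruence-distributive. We put $\Q=\ISP(\M)$ and let $m\geq2$ bound the sizes of the members of $\M$. All algebras considered belong to $\V$. We call $\Q$ \emph{finitely based} if it is axiomatised by finitely many quasi-identities.

Let $\CS\supseteq\M$ contain one algebra from each isomorphism class in $\mathbb{HS}(\M)$. By J\'onsson's Lemma \cite{Jo} it contains a copy of each subdirectly irreducible algebra in $\V$. A \emph{point} of $A$ is a homomorphism from $A$ onto a member of $\CS$. So the points of $A$ separate its elements. Composition of maps is written by juxtaposition, and $\circ$ is reserved for the relational product. For maps $x_1,\dots,x_k$ with domain $A$ we write
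\[
\rel{x_1,\dots,x_k}=\{\,(x_1(a),\dots,x_k(a))\mid a\in A\,\}.
\]

\begin{lemma}\label{lem:jonsson}
Let $A\leq\prod_{i\in I}B_i$ and let $h\colon A\to N$ be a homomorphism, where $N\in\CS$. There are at most $m$ ultrafilters on $I$ such that $h(a)=h(b)$ whenever $\{i\mid a_i=b_i\}$ belongs to each of them. One ultrafilter suffices if $h(A)$ is subdirectly irreducible. If $I$ is finite, then $h$ depends on at most $m$ coordinates.
\end{lemma}

\begin{proof}
The subdirectly irreducible case is J\'onsson's Lemma. In general $h(A)$ has at most $m$ elements, so it is a subdirect product of at most $m$ subdirectly irreducible algebras. Ultrafilters on a finite set are principal.
\end{proof}

An operation of arity $r\geq3$ is a \emph{near-unanimity operation} if it takes the value $s$ whenever at least $r-1$ of its arguments equal $s$. We need the Baker--Pixley Theorem \cite{BP} in the following form. Let $R$ be a subset of a finite product which is closed under $r$-ary near-unanimity operations acting coordinatewise. Then $R$ contains every tuple whose restrictions to fewer than $r$ coordinates all extend to members of $R$.

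\begin{lemma}\label{lem:nu}
Let $B_1,\dots,B_k$ be finite algebras, and let finitely many subalgebras of products $B_i\times B_j$ be given. Then there are near-unanimity operations of a common arity on the sets $B_i$ which, acting coordinatewise, preserve these subalgebras.
\end{lemma}

\begin{proof}
Barto \cite{Bar} proved that if finitely many relations on a finite set are preserved by a sequence of J\'onsson operations, then they are preserved by a near-unanimity operation. Apply this to $\prod_i B_i$, with the kernels of the projections and the relations $\{(a,b)\mid(a_i,b_j)\in R\}$ for the given $R\leq B_i\times B_j$. Since the resulting operation preserves the kernels, it induces operations on the factors, and these are as required.
\end{proof}

These operations need not be term operations. For algebras with a lattice reduct the median serves, and Barto's theorem is not needed.

Let $\Q_n$ be the class of algebras in $\V$ whose $n$-generated subalgebras lie in $\Q$. A finite algebra in $\V$ is \emph{critical} if it is not in $\Q$ but all its proper subalgebras are.

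\begin{lemma}\label{lem:critical}
If $\Q$ is finitely based, then $\Q=\Q_n$ for some $n$. If the sizes of the critical algebras are bounded, then $\Q$ is finitely based.
\end{lemma}

\begin{proof}
For the first claim let $n$ bound the number of variables in a basis. For the second, choose in each critical algebra two distinct elements $a,b$ which no homomorphism into a member of $\M$ separates. The quasi-identity which says that the operation tables of this algebra imply $a=b$ holds in $\Q$ and fails in the algebra. As $\V$ is locally finite, each member of $\V\setminus\Q$ has a critical subalgebra. So these finitely many quasi-identities axiomatise $\Q$ relative to $\V$. Finally, $\V$ is finitely based by Baker's theorem \cite{Ba}.
\end{proof}

Let $x\colon A\to B$ be a homomorphism with $B$ finite. Its \emph{type} is
\[
\tp(x)=\{\,(N,R)\mid N\in\CS,\ R\subseteq B\times N,\ \rel{x,h}\subseteq R\text{ for some homomorphism }h\colon A\to N\,\}.
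\]
We call such an $h$ a \emph{witness} for $(N,R)$. Given also $y\colon A'\to B$, we write $x\sqsubseteq y$ if $\tp(x)\subseteq\tp(y)$. This means that for each $N\in\CS$ and $h\colon A\to N$ there is $h'\colon A'\to N$ with $\rel{y,h'}\subseteq\rel{x,h}$. We say that $x$ is \emph{covered} if $\ker h\subseteq\ker x$ for some homomorphism $h$ from $A$ into a member of $\M$.

\begin{lemma}\label{lem:basic}
The following hold, whenever the composites are defined.
\begin{enumerate}
\item[(i)] $x\sqsubseteq xf$, and $x\sqsubseteq y$ implies $gx\sqsubseteq gy$.
\item[(ii)] If $x\sqsubseteq y$ and $x$ is covered, then $y$ is covered.
\item[(iii)] $A\in\Q$ if and only if each point of $A$ with subdirectly irreducible codomain is covered.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), note that $\ker h\subseteq\ker x$ says that in $\rel{x,h}$ the second coordinate determines the first, and this property passes to subsets. If $A\in\Q$, then Lemma~\ref{lem:jonsson} shows that each point as in (iii) is covered, because an ultraproduct of members of $\M$ is isomorphic to a member of $\M$. The converse holds because these points separate the elements of $A$.
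\end{proof}

The next lemma shows how types behave under gluing.

\begin{lemma}\label{lem:glue}
For $1\leq i\leq k$ let $y_i\colon C_0\to S_i$ and $z_i\colon C_i\to S_i$ be surjective homomorphisms between finite algebras. Let
\[
C=\{\,(c_0,\dots,c_k)\in C_0\times\dots\times C_k\mid y_i(c_0)=z_i(c_i)\text{ for }1\leq i\leq k\,\},
\]
with projections $\pi_i$. If $u\colon A\to C_0$ satisfies $z_i\sqsubseteq y_iu$ for $1\leq i\leq k$, then $\pi_0\sqsubseteq u$.
\end{lemma}

\begin{proof}
Let $h\colon C\to N$ with $N\in\CS$. Each $\pi_i$ is surjective, so there are points $h_i\colon C_i\to N_i$ with $\ker(h_i\pi_i)=\ker h\vee\ker\pi_i$. By distributivity these congruences intersect in $\ker h$. Hence there is a homomorphism $g$ from $P=\rel{h_0\pi_0,\dots,h_k\pi_k}$ to $N$ such that
\[
h(c_0,\dots,c_k)=g(h_0(c_0),\dots,h_k(c_k)).
\]
For $i\geq1$ choose $h_i'\colon A\to N_i$ with $\rel{y_iu,h_i'}\subseteq\rel{z_i,h_i}$. Given $a\in A$, there are then $c_i\in C_i$ with $z_i(c_i)=y_iu(a)$ and $h_i(c_i)=h_i'(a)$. So $c=(u(a),c_1,\dots,c_k)$ lies in $C$, and $(h_0u(a),h_1'(a),\dots,h_k'(a))$ lies in $P$. Let $h'(a)$ be the image of the latter tuple under $g$. Then $h'$ is a homomorphism and $(u(a),h'(a))=(\pi_0(c),h(c))$.
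\end{proof}

\section{Gluing along digraphs}\label{sec:digraphs}

We begin with an example which shows why chromatic number is relevant. It is not needed for the proofs.

\begin{example}
For a finite graph $G$, with loops and multiple edges allowed, let $A(G)$ be the Boolean algebra of all sets of vertices and edges. Equip it with the operator which sends $U$ to the set of edges having an end in $U$. Homomorphisms $A(G)\to A(H)$ correspond to graph homomorphisms $H\to G$. Take $\M=\{A(K_1+K_2+K_3)\}$. For non-empty $G$ we then have $A(G)\in\Q$ if and only if $G$ has a triangle or a loop. An $n$-generated subalgebra corresponds to a quotient of $G$ with at most $2^n$ vertices. So a simple triangle-free graph of chromatic number greater than $2^n$ gives an algebra in $\Q_n\setminus\Q$.
\end{example}

In general large girth is not enough, because a relation such as a lattice order is transmitted along directed paths of any length. Our digraphs are finite oriented simple graphs. Connectedness, forests and chromatic number refer to the underlying graph. We call a digraph \emph{$\ell$-sparse} if every union of at most $\ell$ directed paths in it is a forest. The following construction, a variant of Tutte's, is the one used in \cite{CHLN}.

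\begin{lemma}\label{lem:sparse}
For all $\ell,q\geq1$ there is a connected $\ell$-sparse digraph of chromatic number greater than $q$.
\end{lemma}

\begin{proof}
For $q=1$ take a single edge. Suppose that $G$ serves for $q$ and has $k$ vertices. By a theorem of Erd\H os and Hajnal \cite{EH}, there is a finite $k$-uniform hypergraph whose incidence graph has no cycle of length at most $\ell$, and in which every $(q+1)$-colouring leaves some hyperedge monochromatic. Start with its vertices. For each hyperedge add a new copy of $G$ and a perfect matching directed from that copy to the hyperedge.

A proper $(q+1)$-colouring of the result would colour some copy of $G$ with $q$ colours, so none exists. A directed path contains at most one matching edge, and its other edges lie in one copy. Consider a cycle in a union of $\ell$ directed paths. It cannot lie within one copy, since $G$ is $\ell$-sparse. So its matching edges give a non-empty closed trail of length at most $\ell$ in the incidence graph, which is impossible. Finally pass to a component of largest chromatic number.
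\end{proof}

Let $d_1,d_2\colon B\to D$ be surjective homomorphisms between finite algebras. For a digraph $G$, let $B[G]$ be the algebra of all families which assign an element $s_v\in D$ to each vertex $v$ and an element $b_e\in B$ to each edge $e$, subject to
\[
d_1(b_e)=s_v\quad\text{and}\quad d_2(b_e)=s_w\qquad\text{for }e=(v,w).
\]
Its projections are denoted by $\pi_v$ and $\pi_e$. If $G$ is a tree they are surjective, since values can be chosen one edge at a time.

\begin{lemma}\label{lem:tree}
Suppose that $\tp(d_1)=\tp(d_2)$. If $T$ is an oriented tree and $v$ is a vertex of $T$, then $\pi_v\colon B[T]\to D$ satisfies $\pi_v\sqsubseteq d_1$.
\end{lemma}

\begin{proof}
We use induction on the number of edges. If there are none, then $\pi_v=\id_D\sqsubseteq d_1$. Suppose that $v$ lies on just one edge, say $e=(v,w)$; the opposite orientation is symmetric. Then $B[T]$ is obtained by gluing $B[T-v]$ to $B$ along $\pi_w$ and $d_2$. Lemma~\ref{lem:glue}, with $u=\id_B$, gives $\pi_e\sqsubseteq\id_B$, whence $\pi_v=d_1\pi_e\sqsubseteq d_1$. Otherwise $T$ is a union of smaller trees $T_i$ meeting only in $v$. Apply Lemma~\ref{lem:glue} with $C_0=D$, $C_i=B[T_i]$, $y_i=\id_D$ and $u=d_1$.
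\end{proof}

We call the pair $(d_1,d_2)$ \emph{homogeneous} if $\tp(d_1)=\tp(d_2)$ and the relation $R=\rel{d_1,d_2}$ satisfies
\begin{equation}\label{eq:hom}
R\subseteq(R\circ R)\cap(R\circ R^{-1})\cap(R^{-1}\circ R).
\end{equation}

\begin{proposition}\label{prop:digraph}
Let $(d_1,d_2)$ be homogeneous and let $q\geq1$. There is a connected digraph $G$ of chromatic number greater than $q$ such that, on $B[G]$, every $\pi_e$ is surjective and every $\pi_v$ satisfies $\pi_v\sqsubseteq d_1$.
\end{proposition}

\begin{proof}
Let $\nu$ be a near-unanimity operation on $D$ preserving $R$, and let $r$ be its arity. Take $G$ from Lemma~\ref{lem:sparse}, with
\[
\ell=4r|D|^2+(m+1)+8(m+1)|D|^{2m+3}.
\]
Let $\lambda$ be the equivalence relation generated by $R$. To a path in $G$ we associate the product, taken along the path, of $R$ for each forward edge and $R^{-1}$ for each backward edge. The \emph{blocks} of a path are its maximal directed subpaths. We proceed through four claims.

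\smallskip\noindent{\bf 1.} \emph{The product along a path with at least $2|D|$ blocks is $\lambda$.}

The product is contained in $\lambda$. By \eqref{eq:hom}, each positive power of $R$ contains $R$. So the product contains an alternating product of at least $2|D|$ factors $R$ and $R^{-1}$. Each of $R\circ R^{-1}$ and $R^{-1}\circ R$ is reflexive, symmetric and contains $R$, so its $|D|$-th power is $\lambda$. Also $\lambda\circ R=\lambda\circ R^{-1}=\lambda$, since both projections of $R$ are onto $D$. This proves the claim. It also shows that $\nu$ preserves $\lambda$, and hence each $\lambda$-class.

\smallskip
Fix a $\lambda$-class $K$, and let $W$ be a set of vertices. A forest $F$ in $G$ \emph{obstructs} a map $f\colon W\to K$ if no extension of $f$ to all the vertices, with values in $K$, sends every edge of $F$ into $R$. Call $f$ \emph{admissible} if no forest obstructs it. The admissible maps on $W$ are closed under $\nu$. By the Baker--Pixley Theorem, applied to each forest, $f$ is admissible if all its restrictions to fewer than $r$ vertices are.

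\smallskip\noindent{\bf 2.} \emph{An inadmissible $f\colon W\to K$ is obstructed by a union of at most $4|W||D|$ directed paths.}

Take an obstructing forest $F$ with as few edges as possible. Each leaf of $F$ lies in $W$, as otherwise its value could be chosen last. Hence $F$ is a union of at most $2|W|$ paths whose interior vertices lie outside $W$ and have degree two in $F$. Each of these has fewer than $2|D|$ blocks, as otherwise, by Claim~1, its interior could be filled in last.

\smallskip\noindent{\bf 3.} \emph{An admissible $f\colon W\to K$ extends to a map sending every edge of $G$ into $R$.}

It suffices to extend $f$ admissibly to one further vertex $w$. We use induction on $|W|$. Let $|W|<r$, and suppose that all $|K|$ extensions are inadmissible. The obstructions given by Claim~2 together comprise at most $4r|D|^2$ directed paths. Their union is therefore a forest, and it obstructs $f$, a contradiction.

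Now let $w_1,\dots,w_r$ be distinct members of $W$. By induction the restriction of $f$ to $W\setminus\{w_i\}$ extends admissibly by some value $s_i$ at $w$. Give $w$ the value $s=\nu(s_1,\dots,s_r)$. Let $Y\subseteq W$ with $|Y|\leq r-2$. By the case already treated, there is an admissible $g_i$ on $Y\cup\{w\}$ which agrees with $f$ on $Y\setminus\{w_i\}$ and takes the value $s_i$ at $w$. Then $\nu(g_1,\dots,g_r)$ is admissible, agrees with $f$ on $Y$, and takes the value $s$ at $w$. So all restrictions of our extension to fewer than $r$ vertices are admissible, as required.

\smallskip\noindent{\bf 4.} \emph{For each non-empty set $Z$ of at most $m+1$ edges of $G$ there is an oriented tree $T$ containing $Z$ such that each element of $B[T]$ agrees on $Z$ with an element of $B[G]$.}

Let $W$ be the set of ends of the edges in $Z$. For each inadmissible map from $W$ into a $\lambda$-class choose an obstruction as in Claim~2. By the choice of $\ell$, these obstructions together with $Z$ form a forest. Add new edges to make it a tree $T$. The vertex values of an element of $B[T]$ lie in one $\lambda$-class, and their restriction to $W$ is admissible by construction. Extend this restriction by Claim~3. Keep the given values on $Z$, and choose suitable elements of $B$ on the other edges of $G$.

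\smallskip
Claim~4, with $Z=\{e\}$, shows that $\pi_e$ is surjective. Now let $h\colon B[G]\to N$ with $N\in\CS$. The edge projections separate the elements of $B[G]$. So, by Lemma~\ref{lem:jonsson}, both $h$ and $\pi_v$ factor through the projection onto a set $Z$ of at most $m+1$ edges, one of which contains $v$. By Claim~4, $h$ induces a homomorphism $h'\colon B[T]\to N$ with $\rel{\pi_v,h'}\subseteq\rel{\pi_v,h}$. Lemma~\ref{lem:tree} completes the proof.
\end{proof}

\section{From homomorphisms to ordered sets and back}\label{sec:order}

A \emph{tree of algebras} consists of a finitely branching tree $T$ with root $o$, a finite algebra $C_v$ for each node $v$, and surjective homomorphisms $y_w\colon C_v\to S_w$ and $x_w\colon C_w\to S_w$ for each child $w$ of $v$. The tree may be infinite, but only finitely many different algebras and maps may occur. Its \emph{limit} is
\[
A=\Bigl\{\,a\in\prod_{v}C_v\Bigm| y_w(a_v)=x_w(a_w)\text{ whenever $w$ is a child of $v$}\,\Bigr\}.
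\]
A compatible family on a subtree extends to an element of $A$. In particular the projections $\pi_v$ are surjective. We put $z_w=x_w\pi_w=y_w\pi_v$.

A homomorphism on $A$ may depend on infinitely many coordinates, and Lemma~\ref{lem:glue} says nothing about such homomorphisms. To deal with them we pass to an ordered set. Call a subset of $A$ \emph{local at $v$} if it has the form $\pi_v^{-1}(U)$; equivalently, its characteristic function is $\omega\pi_v$ for some $\omega\colon C_v\to\{0,1\}$. We order the local sets by inclusion. The relations between the projections can be recovered from this order:
\begin{equation}\label{eq:back}
(s,t)\notin\rel{\pi_v,\pi_w}\iff\pi_v^{-1}(\{s\})\subseteq\pi_w^{-1}(C_w\setminus\{t\}).
\end{equation}
We say that the tree of algebras has \emph{finite depth} if there is a number $\delta$ which bounds the number of strict inclusions in every chain
\[
z_{w_0}^{-1}(U_0)\subseteq z_{w_1}^{-1}(U_1)\subseteq\dots\subseteq z_{w_k}^{-1}(U_k)
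\]
in which each $w_{i+1}$ is a child of $w_i$. We assume finite depth for the rest of this section.

\begin{lemma}\label{lem:chain}
Let $P$ be local at $v$ and $P'$ be local at $w$, with $P\subseteq P'$. Then $P$ and $P'$ are joined by a chain of at most $2\delta+3$ inclusions, each between two sets local at a common node. Moreover, the nodes at which a given local set is local form a subtree.
\end{lemma}

\begin{proof}
Let $v=v_0,\dots,v_k=w$ be the path from $v$ to $w$. For $1\leq i\leq k$ let $z_i=z_u$, where $u$ is whichever of $v_{i-1},v_i$ is a child of the other. Put $P_0=P$, $P_i=z_i^{-1}(z_i(P_{i-1}))$ and $P_{k+1}=P'$. Then $P_i$ and $P_{i+1}$ are local at $v_i$, and $P_0\subseteq\dots\subseteq P_k$.

We show by induction that $P_i\subseteq P'$ for $1\leq i\leq k$. Let $a\in P_i$ and choose $a'\in P_{i-1}$ with $z_i(a')=z_i(a)$. Deleting the edge between $v_{i-1}$ and $v_i$ splits $T$ in two. Let $a''\in A$ agree with $a'$ on the part containing $v$ and with $a$ on the other part. Then $a''\in P_{i-1}\subseteq P'$ and $a''_w=a_w$, so $a\in P'$. In particular, if $P=P'$ then all the $P_i$ coincide, which proves the last assertion.

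The path first approaches the root and then recedes from it. On the receding part the sets $P_i$ form a chain as in the definition of finite depth. On the approaching part their complements, read backwards, do so. This accounts for every inclusion except the first, the last and the one at the turning node. It remains to delete repetitions.
\end{proof}

We record the nodes and the local sets together in a relational structure $X$, whose universe is their disjoint union. It has a unary relation $\{o\}$. For each algebra $C$ occurring at a node, and each $U\subseteq C$, it has the relations
\[
\{\,v\mid C_v=C\,\}\qquad\text{and}\qquad\{\,(v,\pi_v^{-1}(U))\mid C_v=C\,\}.
\]
Its signature is finite. Subsets of $X$ are regarded as induced substructures.

\begin{lemma}\label{lem:certificate}
For each $k$ there is a number $L$ with the following property. Any nodes $w_1,\dots,w_k$ lie in a set $K\subseteq X$ of at most $L$ elements such that every homomorphism $\varphi\colon K\to X$ satisfies
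\[
\rel{\pi_{\varphi(w_1)},\dots,\pi_{\varphi(w_k)}}\subseteq\rel{\pi_{w_1},\dots,\pi_{w_k}}.
\]
\end{lemma}

\begin{proof}
Let $Y$ consist of the $w_i$ and the branching nodes of the subtree which they span. Then $|Y|\leq2k$, and that subtree is a union of internally disjoint paths between members of $Y$. So a family indexed by $Y$ extends to an element of $A$ provided each pair of its entries does.

For distinct $v,w\in Y$ and each $(s,t)\in(C_v\times C_w)\setminus\rel{\pi_v,\pi_w}$, apply Lemma~\ref{lem:chain} to the inclusion in \eqref{eq:back}. Let $K$ consist of $Y$, the sets in these chains, and a common node for each consecutive pair of sets. The size of $K$ is bounded independently of the $w_i$.

A homomorphism $\varphi\colon K\to X$ sends $\pi_u^{-1}(U)$ to $\pi_{\varphi(u)}^{-1}(U)$ whenever this set and the node $u$ both lie in $K$. It therefore preserves every inclusion in our chains. By \eqref{eq:back}, $\rel{\pi_{\varphi(v)},\pi_{\varphi(w)}}\subseteq\rel{\pi_v,\pi_w}$ for all $v,w\in Y$. Hence, for $a\in A$, the family $(a_{\varphi(v)})_{v\in Y}$ extends to an element of $A$.
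\end{proof}

The next lemma is an instance of the theory of centred colourings \cite{NO,PS}. We include a proof because $X$ is infinite.

\begin{lemma}\label{lem:colour}
For each $p\geq1$ there is a colouring of $X$ with finitely many colours such that, for each set $I$ of at most $p$ colours, the substructure $X_I$ of elements with colours in $I$ has an endomorphism $\varphi_I$ with finite image.
\end{lemma}

\begin{proof}
The \emph{bag} at $v$ consists of $v$ and the sets local at $v$. Bags have bounded size. Call two distinct elements \emph{adjacent} if they share a bag. By Lemma~\ref{lem:chain}, the nodes whose bags contain a given element $\xi$ form a subtree; let $t(\xi)$ be its node nearest the root. Enumerate $X$ so that the distance of $t(\xi)$ from the root never decreases. Every earlier element adjacent to $\xi$ lies in the bag at $t(\xi)$. So these elements are boundedly many and pairwise adjacent. Draw an arrow from $\xi$ to each of them. Using finitely many colours, we can colour $X$ in order so that each element differs in colour from all other elements reachable from it along at most $p$ arrows.

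Let $|I|\leq p$, let $K\subseteq X_I$ be non-empty and connected under adjacency, and let $\eta$ be its first element. Take a shortest path in $K$ from some $\xi\neq\eta$ to $\eta$. No interior element is later than both its neighbours, since these would then be adjacent. So the path follows arrows throughout. It has fewer than $p$ arrows, since otherwise it would display $p+1$ colours. Hence $\xi$ and $\eta$ have different colours. Thus every non-empty connected subset of $X_I$ contains some colour exactly once. The same is then true when connectedness refers to the binary relations of $X$.

Now consider all structures, in any fixed finite signature of unary and binary relations, which have a colouring with this last property by at most $p$ colours. We claim that each is homomorphically equivalent to one of finitely many finite structures. This is trivial for $p=0$. For the inductive step take a connected structure and remove a uniquely coloured element $\eta$. Record, by new unary relations, how each remaining element was related to $\eta$. Apply the inductive hypothesis in the enlarged signature, and then restore $\eta$. This proves the claim for connected structures. An arbitrary structure is equivalent to the disjoint union of one representative for each equivalence class of its components. So the claim holds, and $X_I$ has an endomorphism which factors through a finite structure.
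\end{proof}

\begin{theorem}\label{thm:limit}
Let $A$ be the limit of a tree of algebras of finite depth, and let $h\colon A\to N$ be a homomorphism, where $N\in\CS$. There is a homomorphism $h'\colon A\to N$, depending on only finitely many coordinates, such that $\rel{\pi_o,h'}\subseteq\rel{\pi_o,h}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:nu} to the graphs of the maps $x_w$ and $y_w$. It shows that $A$ is closed under coordinatewise near-unanimity operations of some arity $k+1$. By the Baker--Pixley Theorem and compactness, a family indexed by a set of nodes extends to an element of $A$ provided its restrictions to at most $k$ nodes do.

Let $c$ bound the sizes of the $C_v$, and take $L$ from Lemma~\ref{lem:certificate}. Apply Lemma~\ref{lem:colour} with $p=L(m+1)^k2^{c^k}$. We partition the nodes into finitely many classes. The root forms a class by itself. Two other nodes are in the same class if they carry the same algebra, have the same colour, and have the same image under every $\varphi_I$ defined on them. Each ultrafilter supplied by Lemma~\ref{lem:jonsson} contains a class. So $h$ factors through the projection of $A$ onto a union $Z$ of at most $m+1$ classes, one of which is $\{o\}$.

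The \emph{shape} of a tuple $(w_1,\dots,w_k)\in Z^k$ consists of the sequence of classes of its entries and the relation $\rel{\pi_{w_1},\dots,\pi_{w_k}}$. At most $(m+1)^k2^{c^k}$ shapes occur. Choose one tuple of each shape, and a set $K$ for it as in Lemma~\ref{lem:certificate}. Let $I$ be the set of colours used in these sets. Then $|I|\leq p$ and $Z\subseteq X_I$. The map $\varphi=\varphi_I$ fixes $o$ and is constant on each class in $Z$. The inclusion in Lemma~\ref{lem:certificate} holds for the chosen tuples. Both its sides depend only on the shape, so it holds for every tuple in $Z^k$.

It follows that, for each $a\in A$, there is $a'\in A$ with $a'_v=a_{\varphi(v)}$ for all $v\in Z$. Put $h'(a)=h(a')$. This is a well-defined homomorphism, because $h$ factors through the projection onto $Z$. It depends only on the coordinates in the finite set $\varphi(Z)$. Finally $(a_o,h'(a))=(a'_o,h(a'))$.
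\end{proof}

\section{Recognising finite bases}\label{sec:bases}

To build an algebra in $\Q_n$ we must provide for every pair of its elements. One application of Proposition~\ref{prop:digraph} will provide for the pairs separated by one point, but it creates new points which need attention in turn. We organise this process as a tiling of a tree. Put
\[
b=m^{m^2+3},\qquad \tau=|\CS|\,2^{m^3},\qquad b^+=b\,m^{(|\CS|m^b+2)\tau}.
\]
Note that $\tau$ bounds the number of pairs $(N,R)$ which can belong to the type of a homomorphism into a given algebra with at most $m^2$ elements.

A \emph{tile} consists of a surjective homomorphism $f\colon B^+\to B$, where $|B|\leq b$ and $|B^+|\leq b^+$, together with points $x\colon B\to S$ and $c_1,c_2\colon B\to S'$, subject to two conditions.
\begin{enumerate}
\item[(T1)] The maps $d_i\colon a\mapsto(x(a),c_i(a))$ have the same image $D$, and $d_1f,d_2f\colon B^+\to D$ form a homogeneous pair.
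\item[(T2)] Let $E=\{a\in B\mid c_1(a)=c_2(a)\}$. Any two elements of $E$ separated by $x$ are separated by a homomorphism from $E$ into a member of $\M$.
\end{enumerate}
The \emph{ports} of the tile are all the points of $B$. Membership of a finite algebra in $\V$ is decidable, since it amounts to its homomorphisms into members of $\CS$ separating its elements. So we can compute a finite list containing every tile up to isomorphism, and we use only tiles from this list.

A \emph{tiling} is a rooted tree with a tile at each node, and with one child of that node for each port of the tile, such that:
\begin{enumerate}
\item[(a)] if a node has data $f,x$, and its child at the port $y$ has data $f',x'$, then $yf$ and $x'f'$ have the same codomain and the same type;
\item[(b)] at the root, $S$ is subdirectly irreducible and $xf$ is not covered.
\end{enumerate}
Let $v_0,v_1,\dots$ be a finite or infinite sequence of nodes, with $v_{i+1}$ the child of $v_i$ at the port $y_i$. Let $x_i\colon B_i\to S_i$ be the point $x$ of the tile at $v_i$. A \emph{thread} along this sequence is a choice of sets $U_i\subseteq S_i$ such that
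\[
x_i^{-1}(U_i)\subseteq y_i^{-1}(U_{i+1})
\]
at each step. The step is \emph{strict} if the inclusion is. A tiling is \emph{sound} if no thread has infinitely many strict steps.

We use Rabin's theorems \cite{Ra69,Ra72} on trees of bounded branching labelled from a finite alphabet. They say that it is decidable whether a monadic second-order sentence holds in some such tree, and that if it does then it holds in a \emph{regular} tree. Here a tree is regular if the subtrees rooted at its nodes fall into finitely many isomorphism classes. A thread is described by a path and a finite labelling of that path. So the property of being a sound tiling is expressed by a monadic second-order sentence, which can be computed from $\M$.

Finally, compute a Ramsey number $\rho$ such that every colouring of the pairs from a $\rho$-element set with $2^{m^4}$ colours has a monochromatic triple. Put $j=|\CS|\,2^{m^2+\tau}$ and $\beta=m^{j\rho}$.

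\begin{proposition}\label{prop:totiling}
If some critical algebra has more than $\beta$ elements, then there is a sound tiling.
\end{proposition}

\begin{proof}
Let $A$ be such an algebra. Its points separate its elements, so it has more than $j\rho$ points. We first construct a tile for each point $x\colon A\to S$.

Classify the points $c$ of $A$ by their codomain $S'$, the image $D$ of the map $d\colon a\mapsto(x(a),c(a))$, and the type of $d\colon A\to D$. There are at most $j$ classes, so one has at least $\rho$ members. Order these, and colour a pair $c<c'$ by the relation $\rel{d,d'}$. We obtain distinct points $c_1,c_2,c_3$ in one class with
\[
\rel{d_1,d_2}=\rel{d_1,d_3}=\rel{d_2,d_3}=R.
\]
The triples $(d_1(a),d_2(a),d_3(a))$ show that $\rel{d_1,d_3}\subseteq R\circ R$, that $\rel{d_1,d_2}\subseteq R\circ R^{-1}$, and that $\rel{d_2,d_3}\subseteq R^{-1}\circ R$. So $(d_1,d_2)$ is homogeneous.

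The equaliser $E_A$ of $c_1$ and $c_2$ is a proper subuniverse of $A$. Suppose it is non-empty. Then it belongs to $\Q$. By Lemma~\ref{lem:jonsson}, at most $m$ homomorphisms from $E_A$ into members of $\M$ suffice to separate all pairs in $E_A$ which $x$ separates. By the same lemma each of them is determined on $E_A$ by at most $m$ points of $A$. Let $g\colon A\to B$ be the quotient by the intersection of the kernels of these points and of $x,c_1,c_2$. If $E_A$ is empty, use only $x,c_1,c_2$. Then $|B|\leq b$. The maps $x,c_1,c_2$ descend to $B$, where the equaliser is $g(E_A)$. The chosen homomorphisms on $E_A$ descend to $g(E_A)$, so (T2) holds.

The algebra $B$ has at most $|\CS|m^b$ points. Let $u$ range over these and the two maps $B\to D$ induced by $d_1,d_2$. Choose a witness for each member of each $\tp(ug)$. Let $B^+$ be the quotient of $A$ by the intersection of $\ker g$ with the kernels of these witnesses, and let $f\colon B^+\to B$ be the induced map. Then $|B^+|\leq b^+$. Also $\tp(uf)=\tp(ug)$ for each $u$: one inclusion is Lemma~\ref{lem:basic}(i), and the other holds because the witnesses descend to $B^+$. In particular (T1) holds, and we have a tile.

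By Lemma~\ref{lem:basic}(iii), $A$ has an uncovered point with subdirectly irreducible codomain. Put its tile at the root. At each port $y$ of a tile already placed, with quotient map $g$, put the tile of the point $yg$ of $A$. The equalities of types give (a) and (b). A thread lifts to an increasing sequence of subsets of $A$, and its strict steps lift to strict inclusions. Since $A$ is finite, the tiling is sound.
\end{proof}

\begin{proposition}\label{prop:fromtiling}
If there is a sound tiling, then $\Q_n\neq\Q$ for every $n\geq1$.
\end{proposition}

\begin{proof}
We may take the tiling to be regular, with $k$ isomorphism classes of subtrees. No thread then has more than $\delta=k2^m$ strict steps. For otherwise two of its strict steps would start at isomorphic subtrees with the same set $U$, and the segment between them could be repeated for ever.

For each tile apply Proposition~\ref{prop:digraph} to $(d_1f,d_2f)$, with $q=m^n$, to obtain a digraph $G$. Put $C=B[G]$, and let $\hat f\colon B^+[G]\to C$ apply $f$ on each edge. The maps $\pi_e\colon C\to B$ are surjective, since $\pi_e\hat f=f\pi_e$. As $G$ is connected and $x$ is the first component of both $d_1$ and $d_2$, the map $\hat x=x\pi_e$ does not depend on $e$. It is the first component of each vertex projection. So Proposition~\ref{prop:digraph} and Lemma~\ref{lem:basic}(i) give
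\begin{equation}\label{eq:root}
\hat x\hat f\sqsubseteq xf.
\end{equation}

We build a tree of algebras whose nodes lie over nodes of the tiling, starting with a root $o$ over the root. A node $v$ carries the algebra $C$ of the tile beneath it. It has a child $w$ for each port $y$ of that tile and each edge $e$ of its digraph. This child lies over the child at $y$ in the tiling. The gluing maps are $y_w=y\pi_e$ and the map $\hat x$ of the tile beneath $w$. Let $A$ be the limit.

\smallskip\noindent{\bf 1.} \emph{$A\in\Q_n$.}

Let $F\leq A$ be generated by $n$ elements, and let $a\neq a'$ in $F$. They differ at some node $v$, hence at some edge of its digraph, and hence at some port. So $\hat x(a_w)\neq\hat x(a'_w)$ for a child $w$ of $v$. Work with the tile and the digraph belonging to $w$. Each generator assigns to each vertex an element of $D\subseteq S\times S'$. Colour the vertex by the $n$ second components so obtained. There are at most $m^n$ colours, so the two ends of some edge $e$ have the same colour. Then $\pi_e\pi_w$ maps the generators, and hence all of $F$, into $E$. The images of $a$ and $a'$ are separated by $x$. By (T2), a homomorphism from $F$ into a member of $\M$ separates $a$ and $a'$. Thus $F\in\Q$.

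\smallskip
For a node $v$ let $A_{v,i}$ be the limit of the finite subtree consisting of $v$ and its first $i$ generations of descendants. Let $x_{v,i}$ be the map $\hat x\pi_v$ on $A_{v,i}$.

\smallskip\noindent{\bf 2.} \emph{$x_{v,i}\sqsubseteq xf$, where $x$ and $f$ belong to the tile beneath $v$.}

For $i=0$ we have $\hat x\sqsubseteq\hat x\hat f\sqsubseteq xf$. Assume the claim for $i$, and let $w$ be the child of $v$ given by $y$ and $e$. By the inductive hypothesis, condition (a) and Lemma~\ref{lem:basic}(i),
\[
x_{w,i}\sqsubseteq yf\sqsubseteq yf\pi_e=y_w\hat f.
\]
Now $A_{v,i+1}$ is obtained by gluing the algebras $A_{w,i}$ to $C$. Lemma~\ref{lem:glue}, with $u=\hat f$, shows that its projection onto $C$ satisfies $\pi_v\sqsubseteq\hat f$. Compose with $\hat x$ and use \eqref{eq:root}.

\smallskip\noindent{\bf 3.} \emph{$A\notin\Q$.}

Let $v\neq o$, and let $w$ be its child given by $y$ and $e$. Then $z_v=x\pi_e\pi_v$ and $z_w=y\pi_e\pi_v$, and $\pi_e\pi_v$ maps $A$ onto $B$. So a chain as in the definition of finite depth gives a thread with the same strict steps. Hence our tree of algebras has finite depth.

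Suppose that $A\in\Q$. By (b) and Lemma~\ref{lem:basic}(iii), the point $\hat x\pi_o$ is covered. By Theorem~\ref{thm:limit} it is covered by means of a homomorphism depending on finitely many coordinates. This factors through the surjection $A\to A_{o,i}$ for some $i$, so $x_{o,i}$ is covered. By Claim~2 and Lemma~\ref{lem:basic}(ii), the map $xf$ of the root tile is covered. This contradicts (b).
\end{proof}

We can now assemble our main results.

\begin{theorem}\label{thm:criterion}
Let $\M$ be a finite set of finite algebras of a finite signature which generates a congruence-distributive variety. The following conditions are equivalent:
\begin{enumerate}
\item[(1)] $\ISP(\M)$ is finitely based;
\item[(2)] there is no sound tiling;
\item[(3)] every critical algebra has at most $\beta$ elements.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:critical} and Proposition~\ref{prop:fromtiling} show that (1) implies (2). Proposition~\ref{prop:totiling} shows that (2) implies (3), and Lemma~\ref{lem:critical} that (3) implies (1).
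\end{proof}

\begin{theorem}\label{thm:main}
There is an algorithm which, given the operation tables of a set $\M$ as in Theorem~\ref{thm:criterion}, decides whether $\ISP(\M)$ has a finite basis of quasi-identities.
\end{theorem}

\begin{proof}
Compute the list of tiles and the sentence which describes sound tilings. Rabin's algorithm then decides condition (2) of Theorem~\ref{thm:criterion}.
\end{proof}

\section{Applications: lattices and admissible rules}\label{sec:appl}

A variety of algebras with lattice reducts is congruence-distributive. So Theorem~\ref{thm:main} gives an algorithmic answer to the question of Gorbunov and Smirnov, and to its analogues for expansions of lattices.

\begin{corollary}
It is decidable whether a finite lattice has a finite basis of quasi-identities. The same holds for finite lattices with finitely many further operations, and in particular for finite Heyting algebras, modal algebras and residuated lattices.
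\end{corollary}

The computable bound $\beta$ allows us to find bases as well as to detect them.

\begin{corollary}\label{cor:compute}
Let $\M$ be as in Theorem~\ref{thm:criterion}. If $\Q$ is finitely based, then a finite basis for $\Q$ relative to $\V$ can be computed from $\M$. Moreover, it is decidable whether a given finite set $\Sigma$ of quasi-identities axiomatises $\Q$ relative to $\V$.
\end{corollary}

\begin{proof}
If $\Q$ is finitely based, list the critical algebras by examining all algebras with at most $\beta$ elements. The proof of Lemma~\ref{lem:critical} turns this list into a relative basis. In this case $\Sigma$ is a relative basis exactly when it holds in $\M$ and fails in each critical algebra. If $\Q$ is not finitely based, then by Baker's theorem no finite $\Sigma$ is a relative basis.
\end{proof}

We turn finally to logic. An intermediate or normal modal logic is \emph{tabular} if it is the logic of one finite Heyting or modal algebra. A rule is \emph{admissible} if every substitution which makes its premisses theorems also makes its conclusion a theorem. A \emph{basis} of admissible rules is a set of admissible rules from which all the others are derivable over the logic. Rules correspond to quasi-identities. Under this correspondence the admissible rules are those valid in the free algebra $F(\omega)$ of the variety of the logic. A set of rules is a basis exactly when it axiomatises, relative to that variety, the quasivariety generated by $F(\omega)$; see \cite{Ry}.

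\begin{corollary}
It is decidable whether a tabular intermediate or normal modal logic, given by a finite algebra, has a finite basis of admissible rules. When such a basis exists, one can be computed.
\end{corollary}

\begin{proof}
Let the logic be given by a $k$-element algebra $M$, and put $\V=\HSP(M)$. The free algebra $F(k)$ in $\V$ is finite and can be computed from $M$. It has $M$ as a quotient, so it generates $\V$, and therefore $F(\omega)\in\ISP(F(k))$. As $F(k)$ embeds in $F(\omega)$, the two algebras generate the same quasivariety. By Baker's theorem this quasivariety is finitely based relative to $\V$ if and only if it is finitely based. Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:compute} with $\M=\{F(k)\}$.
\end{proof}

\end{document}
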